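\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Db}{\sD^b}
\newcommand{\stab}[1]{\mathsf{stab}(#1)}
\newcommand{\modc}[1]{\mathsf{mod}(#1)}
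\newcommand{\clext}[1]{\langle #1\rangle}
\newcommand{\GLt}{\widetilde{\mathrm{GL}}{}^+_2(\IR)}
\newcommand{\lotimes}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Murphy's law for stability manifolds]{Murphy's law for stability manifolds\\ of finite-dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stability manifolds of derived-discrete algebras of finite global dimension are contractible, by work of Broomhead, Pauksztello and Ploog \cite{BPP} and of Qiu and Woolf \cite{QW}. We show that for finite-dimensional algebras in general every finite homotopy type occurs: each connected finite CW complex is homotopy equivalent to a connected component of the stability manifold of an algebra which has an acyclic quiver and global dimension at most six. In particular, every finitely presented group is the fundamental group of such a component. The same homotopy types occur for Calabi--Yau categories. The proof uses square-zero extensions of algebras to impose prescribed inequalities between phases.
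\end{abstract}

\maketitle

{\small
\setcounter{tocdepth}{1}
\tableofcontents
}

\section*{Introduction}

\noindent
Bridgeland \cite{Bridgeland} attached to a triangulated category $\sD$ a complex manifold $\stab{\sD}$ of stability conditions. It was long expected that this manifold, or at least each of its connected components, is contractible. Finite-dimensional algebras supplied much of the evidence. Contractibility holds for the bounded derived categories of:
\begin{itemize}
\item Dynkin quivers \cite{QW} and wild Kronecker quivers \cite{DK};
\item derived-discrete algebras of finite global dimension \cite{BPP,QW};
\item all silting-discrete algebras \cite{PSZ,AMY}.
\end{itemize}
In this article we ask which homotopy types can appear for other algebras. The answer, Theorem~\ref{thm:main}, is an instance of Murphy's law in the spirit of Mn\"ev \cite{Mnev} and Vakil \cite{Vakil}.

\begin{maintheorem}
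For every connected finite CW complex $K$ there is a finite-dimensional algebra $A$, with acyclic quiver and of global dimension at most six, such that a connected component of $\stab{\Db(A)}$ is homotopy equivalent to $K$.
\end{maintheorem}

These categories are smooth and proper and have full strong exceptional collections. Stability conditions are taken with respect to the whole Grothendieck group, so the topology does not come from restricting the central charges. It follows that fundamental groups of components can be arbitrary finitely presented groups (Corollary~\ref{cor:groups}). In Corollary~\ref{cor:CY} we obtain the same homotopy types from Calabi--Yau categories.

\medskip

\noindent{\it Categorical aspects: adjoining morphisms.}
To determine a whole component, one has to know where deformations must stop. We arrange this by changing the category. Suppose that $m$ new morphisms $a\to b$ are freely adjoined to $\sD$. Then:
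\begin{itemize}
\item every stability condition in which the phases of $a$ lie below those of $b$ extends to the new category (Proposition~\ref{prop:transfer});
\item semistable representations of the $m$-Kronecker quiver give new semistable objects (Proposition~\ref{prop:kronecker}).
\end{itemize}
If $m$ is large compared with the ratio of the masses involved, the new objects violate the support property when the phases of $a$ and $b$ meet. A wall inside the old stability manifold has thus become an edge of the new one. A region which is completely enclosed by such walls becomes a connected component.

\medskip

\noindent{\it Geometric aspects: inequalities between phases.}
A central charge is a configuration of vectors in the plane, and equality of two phases says that two of these vectors are parallel. As in von Staudt's constructions, on which Mn\"ev's theorem rests, such conditions can express multiplication. In Section~\ref{sec:inequalities} we use them to encode a polynomial inequality. This gives a region of central charges which has the homotopy type of $K$ and is bounded modulo $\mathrm{GL}_2^+(\IR)$.

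\medskip

\noindent{\it The connection.}
The inequalities enclosing this region form cycles, whereas the quiver of $A$ is to have none. The two requirements can be reconciled because a square-zero extension of an algebra gives two functors, inflation and induction, which adjoin morphisms in opposite directions (Lemma~\ref{lem:extension}). Our algebra has three blocks. Inflation provides the inequalities from the first block to the second and from the second to the third, and induction provides those from the third back to the first.

For derived-discrete algebras, the CW complex of silting pairs of \cite{BPP} is a deformation retract of the stability manifold. By contrast, the components found here contain no algebraic heart, so silting objects do not detect them. In particular they differ from the component containing $\modc{A}$, about which we make no claim.

\medskip

\noindent{\it Relationship with earlier counterexamples.}
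Stability manifolds of smooth and proper categories can be disconnected. This was shown by Chang, Haiden and Schroll for Fukaya categories of surfaces \cite{CHS}, and by Nordskova \cite{Nordskova} and Ouchi and Yoshida \cite{OY} for smooth projective varieties. The closest result to ours is due to Chen, Huang, Qiu and Yu \cite{CHQY1}; see also \cite{CHQY2}. They proved that certain strata of quadratic differentials are not aspherical, and deduced that the corresponding stability manifolds have non-contractible components. In their examples the topology is inherited from the strata. Our method is different and allows the homotopy type to be prescribed.

\section{Preliminaries}

\noindent
We fix an algebraically closed field $\kk$ and write $(-)^*$ for the $\kk$-dual. Triangulated categories are $\kk$-linear and Hom-finite, have suspension $\Sigma$, and have Grothendieck groups which are free of finite rank. Subcategories are full and contain $0$.

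\subsection{Extensions} \label{sub:extensions}
For subcategories $\sX,\sY$ of $\sD$, let $\sX*\sY$ consist of the objects $E$ admitting a triangle $X\to E\to Y\to\Sigma X$ with $X\in\sX$ and $Y\in\sY$. The extension closure of $\sX$ is written $\clext{\sX}$. As $*$ is associative, an inclusion $\sY*\sX\subseteq\sX*\sY$ allows us to sort the factors of an iterated extension, and gives $\clext{\sX,\sY}=\clext{\sX}*\clext{\sY}$.

\subsection{Stability conditions}
A stability condition $\sigma=(Z,\cP)$ consists of a central charge $Z\colon K_0(\sD)\to\IC$ and a slicing $\cP$. Equivalently, it is given by the heart $\cP(0,1]$ of a bounded t-structure and a stability function on it with the Harder--Narasimhan (HN) property \cite[Proposition 5.3]{Bridgeland}. The largest and smallest phases of the HN factors of $E\neq0$ are denoted by $\phi^+(E)$ and $\phi^-(E)$.

We require the \emph{support property}: for a fixed norm on $K_0(\sD)\otimes\IR$, there is a constant $C$ with $\|E\|\leq C|Z(E)|$ for all semistable $E$. The space $\stab{\sD}$ of these stability conditions is a union of connected components of the space of locally finite stability conditions; see \cite[Appendix B]{BM}. The group $\GLt$ acts on it, composing central charges with real linear maps and relabelling phases. We use the following standard facts.
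\begin{enumerate}[label=(S\arabic*)]
\item \label{S1} The map $\stab{\sD}\to\Hom(K_0(\sD),\IC)$ is a local homeomorphism, and the constant $C$ can be chosen locally uniformly \cite[Theorem 1.2, Lemma 6.2]{Bridgeland}, \cite{Bayer}.
\item \label{S2} Let $d(\cP,\cP')$ be the infimum of those $\epsilon$ with $\cP'(\phi)\subseteq\cP[\phi-\epsilon,\phi+\epsilon]$ for all $\phi$. This is a generalised metric. Two stability conditions with equal central charges and $d(\cP,\cP')<1$ coincide \cite[Lemmas 6.1, 6.4]{Bridgeland}.
\item \label{S3} A stability function has the HN property if, for each object $E$ and each $c\in\IR$, the subobjects $N\subseteq E$ with $\re Z(N)\leq c$ have finitely many classes \cite[Section 3]{Bayer}.
\end{enumerate}

Let $\IH$ be the open upper half-plane. If $Z$ is understood and $Z(\gamma)\in\IH$, we put $\phi(\gamma)=\frac1\pi\arg Z(\gamma)\in(0,1)$. Set $\omega(z,z')=\im(\bar zz')$. For two such classes, $\phi(\gamma)<\phi(\gamma')$ is equivalent to $\omega(Z(\gamma),Z(\gamma'))>0$.

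\subsection{Triangular algebras}
Modules are finite-dimensional left modules. An algebra $\Lambda$ is \emph{triangular} if it is given by a finite quiver with admissible relations, whose vertices are totally ordered so that all arrows increase. It then has finite global dimension, and $\Db(\Lambda)$ has the Serre functor $\nu=\Lambda^*\lotimes_\Lambda-$. If $\Lambda$ is hereditary and $M$ is indecomposable and not projective, then $\nu M=\Sigma\tau M$ for a module $\tau M$; see \cite{Happel}.

For modules $X,Y$ we write $X\prec Y$ if every vertex in the support of $X$ precedes every vertex in the support of $Y$. In that case $\RHom(Y,X)=0$, as one sees from a minimal projective resolution of $Y$.

\subsection{Kronecker representations}
Let $V$ be a vector space of dimension $m$. A \emph{Kronecker representation} of dimension $(x,y)$ consists of vector spaces $R_1,R_2$ of dimensions $x,y>0$ and a tensor $u\in R_1^*\otimes V\otimes R_2$. Subspaces $R_1',R_2'$ form a \emph{subrepresentation} if $u$ maps to zero in $(R_1')^*\otimes V\otimes R_2/R_2'$. The representation is \emph{semistable} if all subrepresentations satisfy $\dim R_1'/x\leq\dim R_2'/y$. For $x=y=1$ this just means $u\neq0$. The next lemma is well known.

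\begin{lemma} \label{lem:generic}
If $x^2+y^2\leq mxy$, then there is a semistable representation of dimension $(x,y)$.
\end{lemma}

\begin{proof}
Let $s>t$. Pairs of subspaces of dimensions $(sx,ty)$ form a variety of dimension
\[ s(1-s)x^2+t(1-t)y^2<s(1-t)(x^2+y^2)\leq ms(1-t)xy . \]
The last number counts the independent linear conditions on $u$ for a given pair to be a subrepresentation. So a general $u$ has no subrepresentation of this dimension.
\end{proof}

\section{Adjoining morphisms to a triangulated category}

\noindent
In this section we carry stability conditions along functors which add morphisms but keep the Grothendieck group.

\subsection{Transfer of stability conditions}

\begin{definition}
A triangle functor $F\colon\sD\to\sD'$ is an \emph{enlargement} if it is faithful, $\clext{F\sD}=\sD'$, and it induces an isomorphism of Grothendieck groups. We identify $K_0(\sD)$ and $K_0(\sD')$ by means of $F$.

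Let $\sigma\in\stab{\sD}$. A non-empty interval $(\alpha,\beta)$ is a \emph{gap} for $F$ and $\sigma$ if, for all non-zero $E,E'\in\sD$, the map $\Hom(E,E')\to\Hom(FE,FE')$ is bijective unless
\[ \phi^-(E)\leq\alpha+k \quad\text{and}\quad \phi^+(E')\geq\beta+k \quad\text{for some } k\in\IZ. \]
The set of those $\sigma$ which have a gap is denoted by $U(F)$.
\end{definition}

The set $U(F)$ is open and $\GLt$-invariant. The following result is related to the gluing construction of Collins and Polishchuk \cite{CP}, although no semiorthogonal decomposition is involved. The construction of the heart is in the manner of Burklund and Levy \cite{BL}.

\begin{proposition} \label{prop:transfer}
Let $F$ be an enlargement. For each $\sigma=(Z,\cP)\in U(F)$ there is a unique stability condition $F_*\sigma=(Z,\cP')$ on $\sD'$ with $F\cP(\phi)\subseteq\cP'(\phi)$ for all $\phi$. The map $F_*\colon U(F)\to\stab{\sD'}$ is continuous.

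If a gap contains an integer, then $\cP'(0,1]=\clext{F\cP(0,1]}$, and for $E\in\cP(0,1]$ each subobject of $FE$ in this heart is the image of a subobject of $E$.
\end{proposition}

\begin{proof}
Integer translates of gaps are gaps. After rotating $\sigma$ if necessary, we may therefore assume that a gap contains $[-\kappa,\kappa]$, where $0<\kappa<1/3$. Then $F$ is bijective on $\Hom(E,E')$ unless some integer $k$ satisfies
\begin{equation} \label{eq:gap}
\phi^-(E)+\kappa<k<\phi^+(E')-\kappa .
\end{equation}
Put $\sH=\cP(0,1]$ and $\sH'=\clext{F\sH}$.

\emph{Step 1: the heart.} By \eqref{eq:gap}, $F$ is fully faithful on $\sH$ and $\Hom(F\sH,\Sigma^jF\sH)=0$ for $j<0$. An object of $F\sH*\Sigma F\sH$ is the cone of a morphism in $F\sH$, hence the image of the cone of a morphism in $\sH$, and so it lies in $\Sigma F\sH*F\sH$. Extensions in $F\sH*\Sigma^jF\sH$ with $j\geq2$ split. Sorting factors, we find that every object of $\sD'$ is an iterated extension of objects of the $\Sigma^j\sH'$ with $j$ decreasing. By \cite[Lemma 3.2]{Bridgeland}, $\sH'$ is the heart of a bounded t-structure. The functor $F\colon\sH\to\sH'$ is exact, and $Z$ is a stability function on $\sH'$.

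\emph{Step 2: a coarse filtration.} Let $t\in\{\kappa,1-\kappa\}$, $E\in\cP(t,1]$ and $E''\in\cP(0,t]$. No integer satisfies \eqref{eq:gap} for $E'=\Sigma E''$. Hence every extension with subobject $FE''$ and quotient $FE$ comes from $\sH$, where it can be reordered using its HN filtration. We sort as in Section~\ref{sub:extensions}, first for $t=1-\kappa$ and then for $t=\kappa$ inside $\clext{F\cP(0,1-\kappa]}$. This gives
\[ \sH'=\sH_1*\sH_2*\sH_3, \qquad \sH_i=\clext{F\cP(J_i)}, \]
where $J_1=(1-\kappa,1]$, $J_2=(\kappa,1-\kappa]$ and $J_3=(0,\kappa]$. Moreover $\Hom(\sH_i,\sH_j)=0$ for $i<j$. In particular, $\sH_1$ is a torsion class. Write $E_1,E_2,E_3$ for the factors of $E\in\sH'$.

Non-zero objects of $\sH_i$ have phase in $J_i$. The support property for $\sigma$ gives a constant $C$ such that $\|E\|/C$ is at most $-\re Z(E)$ on $\sH_1$, at most $\im Z(E)$ on $\sH_2$, and at most $\re Z(E)$ on $\sH_3$. A semistable object has only one non-zero factor $E_i$, so it satisfies $\|E\|\leq C|Z(E)|$.

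\emph{Step 3: the HN property.} Let $N\subseteq E$ with $\re Z(N)\leq c$. Then $N_1\subseteq E_1$ and $E_1/N_1\in\sH_1$, so $-\re Z(N_1)\leq-\re Z(E_1)$. Next, $\im Z(N_2)\leq\im Z(E)$. Finally, $\re Z(N_3)\leq c-\re Z(N_1)-\re Z(N_2)$. Thus the three norms $\|N_i\|$ are bounded, and \ref{S3} applies. We obtain a stability condition $F_*\sigma$ with heart $\sH'$.

\emph{Step 4: subobjects.} Let $E\in\sH$ and $N\subseteq FE$. We use induction on the length of a filtration of $N$ with factors in $F\sH$. Its first step $FE'\subseteq N$ comes from a subobject $E'\subseteq E$, since $F|_\sH$ is exact and fully faithful. By induction, $N/FE'\subseteq F(E/E')$ equals $F(E''/E')$ for some $E''\subseteq E$, and then $N=FE''$. It follows that $F$ preserves semistability and phases. Any stability condition with this property has a heart containing $\sH'$, hence equal to $\sH'$. This proves uniqueness.

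\emph{Step 5: continuity.} Let $\sigma_1=(Z_1,\cP_1)$ be close to $\sigma$, so that it has a gap containing $[-\kappa,\kappa]$ and $d(\cP,\cP_1)<\kappa$. Write $F_*\sigma_1=(Z_1,\cP_1')$. An object of $\cP_1'(\phi)$ with $\phi\in J_i$ lies in $\clext{F\cP_1(J_i)}$, and $J_i$ has length at most $1-2\kappa$. Hence $d(\cP',\cP_1')<1-\kappa$. By \ref{S1}, there is a stability condition with central charge $Z_1$ which tends to $F_*\sigma$ as $\sigma_1\to\sigma$. Once its slicing is within $\kappa$ of $\cP'$, it equals $F_*\sigma_1$ by \ref{S2}.
\end{proof}

Note that $F$ takes HN filtrations for $\sigma$ to HN filtrations for $F_*\sigma$.

\subsection{New semistable objects}

\begin{definition}
Let $a,b\in\sD$ be non-zero. An enlargement $F$ \emph{adjoins $m$ morphisms from $a$ to $b$} if, for a vector space $V$ of dimension $m$, there are isomorphisms
\begin{equation} \label{eq:adjoin}
\Hom(FE,FE')/\Hom(E,E')\cong\bigoplus_{k\in\IZ}\Hom(E,\Sigma^ka)\otimes V\otimes\Hom(\Sigma^kb,E')
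\end{equation}
which are natural in $E$ and $E'$.
\end{definition}

In this situation $(\phi^+(a),\phi^-(b))$ is a gap whenever it is non-empty. Let $a_+\to a$ be the HN factor of largest phase of $a$, and $b\to b_-$ the HN factor of smallest phase of $b$. Using these two maps, a Kronecker representation $(R_1,R_2,u)$ defines an element of the summand $k=0$ in \eqref{eq:adjoin} for $E=a_+\otimes R_1$ and $E'=b_-\otimes R_2$. We choose a lift
\[ \tilde u\colon F(a_+\otimes R_1)\to F(b_-\otimes R_2). \]
Kronecker quivers are used in a similar way for exceptional pairs in \cite{DHKK}. Here $a$ and $b$ need not be exceptional.

\begin{proposition} \label{prop:kronecker}
Suppose that $0<\phi^-(b)-\phi^+(a)<1$ and that $(R_1,R_2,u)$ is semistable. Then $G=\Sigma^{-1}\mathrm{cone}(\tilde u)$ is $F_*\sigma$-semistable, with phase between $\phi^-(b)-1$ and $\phi^+(a)$.
\end{proposition}

\begin{proof}
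Rotate $\sigma$ so that $\phi^+(a)<1<\phi^-(b)$. Then $a_+$ and $b'=\Sigma^{-1}b_-$ lie in $\sH=\cP(0,1]$, and $\tilde u$ is the class of an exact sequence
\[ 0\to F(b'\otimes R_2)\to G\to F(a_+\otimes R_1)\to0 \]
in $\sH'$. The phase $\psi$ of $G$ satisfies $\phi(b')<\psi<\phi(a_+)$. Put $\theta=\im(e^{-i\pi\psi}Z)$. We must show that $\theta(N)\leq0$ for each $N\subseteq G$.

By Proposition~\ref{prop:transfer}, the image of $N$ in the right-hand term is $FE_1$ and its intersection with the left-hand term is $FE_2$, for subobjects $E_1\subseteq a_+\otimes R_1$ and $E_2\subseteq b'\otimes R_2$. Let $Q=(b'\otimes R_2)/E_2$. The image of $\tilde u$ in $\Hom(FE_1,\Sigma FQ)$ vanishes, because $N/FE_2$ splits the corresponding extension.

Let $R_1'\subseteq R_1$ be the annihilator of the kernel of $R_1^*\to\Hom(E_1,a_+)$, and let $R_2'$ be the kernel of $R_2\to\Hom(b',Q)$. Then $E_1\subseteq a_+\otimes R_1'$ and $b'\otimes R_2'\subseteq E_2$. The maps $\Hom(E_1,a_+)\to\Hom(E_1,a)$ and $\Hom(b_-,\Sigma Q)\to\Hom(b,\Sigma Q)$ are injective, since the other HN factors of $a$ have phase below $1$ and those of $b$ have phase above $1$. We get an injection
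\[ (R_1')^*\otimes V\otimes R_2/R_2'\hookrightarrow\Hom(E_1,a)\otimes V\otimes\Hom(b,\Sigma Q). \]
By naturality of \eqref{eq:adjoin}, it sends the image of $u$ to zero. So $(R_1',R_2')$ is a subrepresentation. Now
\[ \theta(N)=\big(\theta(a_+)\dim R_1'+\theta(b')\dim R_2'\big)-\theta\big((a_+\otimes R_1')/E_1\big)+\theta\big(E_2/(b'\otimes R_2')\big). \]
The first bracket is at most $0$, because $u$ is semistable, $\theta(a_+)>0$ and $\theta(G)=0$. As $a_+$ and $b'$ are semistable, $\theta$ is non-negative on quotients of $a_+\otimes R_1'$ and non-positive on subobjects of $b'\otimes R_2/R_2'$. Hence $\theta(N)\leq0$.
\end{proof}

\section{Inflation versus induction}

\noindent
Let $\Lambda$ be a triangular algebra, $X\prec Y$ non-zero modules and $m\geq1$. Consider the bimodule $M=Y^m\otimes_\kk X^*$ and the split square-zero extension
\[ \Lambda'=\Lambda[X,Y;m]=\Lambda\ltimes M . \]
This algebra has the same vertices as $\Lambda$ and is triangular for the same order. There are two functors $\Db(\Lambda)\to\Db(\Lambda')$: \emph{inflation} $\iota$ along the projection $\Lambda'\to\Lambda$, and \emph{induction} $I=\Lambda'\lotimes_\Lambda-$ along the inclusion $\Lambda\subset\Lambda'$.

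\begin{lemma} \label{lem:extension}
The following statements hold.
\begin{enumerate}[label=(\arabic*)]
\item For $E\in\Db(\Lambda)$ there is a triangle $\iota(M\lotimes_\Lambda E)\to IE\to\iota E\to\Sigma\iota(M\lotimes_\Lambda E)$, and
\[ M\lotimes_\Lambda E\cong\bigoplus_k\Sigma^kY^m\otimes\Hom(E,\Sigma^kX)^* . \]
In particular, $IE\cong\iota E$ for modules $E$ with $X\prec E$.
\item The functor $I$ adjoins $m$ morphisms from $Y$ to $\nu^{-1}X$.
\item The functor $\iota$ adjoins $m$ morphisms from $X$ to $\Sigma Y$.
\item If $T$ is a module with $T\prec Y$, then $I\nu^{-1}T\cong\nu^{-1}\iota T$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are natural isomorphisms
\[ X^*\lotimes_\Lambda E\cong\RHom(E,X)^*\cong\RHom(\nu^{-1}X,E). \]
Statement (1) follows from the first of these and the sequence $0\to M\to\Lambda'\to\Lambda\to0$.

The functor $I$ induces a bijection on indecomposable projective modules, and $\iota$ one on simple modules. As both algebras have finite global dimension, each functor has generating image and induces an isomorphism on $K_0$. By adjunction,
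\[ \Hom(IE,IE')=\Hom(E,E')\oplus\Hom\big(E,Y^m\otimes\RHom(\nu^{-1}X,E')\big), \]
which gives (2).

For (3), apply $\Hom(-,\iota E')$ to the triangle in (1). In each degree, $\iota$ provides a section of the map $\Hom(\iota E,\iota E')\to\Hom(IE,\iota E')=\Hom(E,E')$. The kernel of this map is therefore $\Hom(\Sigma\iota(M\lotimes E),\iota E')$. Since $X\prec Y$, the map $I(M\lotimes E)\to\iota(M\lotimes E)$ is invertible. So the kernel is naturally isomorphic to
\[ \Hom(\Sigma M\lotimes E,E')\cong H^0\big(\RHom(E,X)\otimes\kk^m\otimes\RHom(\Sigma Y,E')\big). \]

For (4), Serre duality shows that $\nu I\nu^{-1}$ is the right adjoint $\RHom_\Lambda(\Lambda',-)$ of restriction. The cone of $\iota T\to\RHom_\Lambda(\Lambda',T)$ is $\RHom_\Lambda(M,T)$, which vanishes if $T\prec Y$.
\end{proof}

\section{Phase inequalities realise all finite homotopy types}
\label{sec:inequalities}

\noindent
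This section involves no categories. We fix a connected finite CW complex $K$ and construct a system of inequalities between phases. Proposition~\ref{prop:region} states that, up to normalisation, the system encloses a region homotopy equivalent to $K$.

\subsection{Encoding a polynomial}

\begin{lemma} \label{lem:polynomial}
There is a polynomial $f\in\IQ[s_1,\ldots,s_d]$ such that $R=\{f\geq0\}\subset\IR^d$ is compact, $0$ is a regular value of $f$, and $\{f>0\}$ is homotopy equivalent to $K$.
\end{lemma}

\begin{proof}
Embed a finite simplicial complex homotopy equivalent to $K$ in the open unit ball of some $\IR^d$. Write a smooth regular neighbourhood inside this ball as $\{f_0\geq0\}$, where $f_0$ is smooth with regular value $0$. Approximate $f_0$ in the $C^1$-norm on $|s|\leq2$ by a rational polynomial, and subtract a large power of $|s|^2/3$. The result $f$ is negative for $|s|\geq1$ and $C^1$-close to $f_0$ on the unit ball, so $\{f\geq0\}$ is isotopic to $\{f_0\geq0\}$.
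\end{proof}

Let $L$ be the $\IQ$-vector space with basis $g_\mu,h_\mu$, where $\mu$ runs over the monomials of degree at most $\deg f$. The constant monomial gives $g_1$ and $h_1$. Put $\zeta=1+i$ and $\zeta'=-1+i$, and for $s\in\IR^d$ define $Z_s\colon L\to\IC$ by
\[ Z_s(g_\mu)=\mu(s)\zeta, \qquad Z_s(h_\mu)=\mu(s)\zeta' . \]
The following \emph{parallel pairs} $(u,u')$ satisfy $\omega(Z_s(u),Z_s(u'))=0$ for all $s$:
\[ (g_\mu,g_1), \qquad (h_\mu,h_1), \qquad (g_{\mu\mu'}+h_\mu,\ g_{\mu'}+h_1) \quad\text{for } \deg\mu\mu'\leq\deg f . \]

We need a second basis of $L$. At $s=(1,\ldots,1)$, choose $e,e'\in L$ with $Z_s(e)=2+i$ and $Z_s(e')=-2+i$. Let $n=\dim L$, let $k_1,\ldots,k_{n-2}$ be a basis of $\ker Z_s$, and let $k_0=-\sum_{j\geq1}k_j$. For large rational $t$, the vectors $e',e+tk_0,\ldots,e+tk_{n-2}$ form a basis in which all members of parallel pairs have strictly positive coordinates. A small perturbation and renumbering gives a basis $e_1,\ldots,e_n$ with the same property, such that
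\begin{equation} \label{eq:basis}
Z_s(e_j)\in\IH \quad\text{and}\quad \phi(e_1)>\phi(e_2)>\cdots>\phi(e_n).
\end{equation}
We call $u=\sum u_je_j$ \emph{positive} if all $u_j>0$.

An affine substitution moves $R$ arbitrarily close to $(1,\ldots,1)$ without changing $\deg f$. So we may assume that all $s\in R$ have positive coordinates and satisfy \eqref{eq:basis}. Write $f=\sum c_\mu\mu$ and $g_f=\sum c_\mu g_\mu$. After multiplying $f$ by a small positive rational number, $h_1+g_f$ is positive. We have
\begin{equation} \label{eq:f}
\omega\big(Z_s(h_1+g_f),Z_s(h_1)\big)=2f(s).
\end{equation}

\begin{lemma} \label{lem:tangent}
Let $s\in R$, and let $W\colon L\to\IC$ be linear with $W(g_1)=W(h_1)=0$. Suppose that $\im(W(u)/Z_s(u))=\im(W(u')/Z_s(u'))$ for all parallel pairs. Then $W$ is a directional derivative at $s$ of the map $s\mapsto Z_s$.
\end{lemma}

\begin{proof}
The hypothesis says that the pairs stay parallel to first order under $Z_s+tW$. The first two kinds of pairs give $W(g_\mu)=x_\mu Z_s(g_\mu)$ and $W(h_\mu)=y_\mu Z_s(h_\mu)$ with $x_\mu,y_\mu\in\IR$. The third kind gives $x_{\mu\mu'}-y_\mu=x_{\mu'}$. Thus $x_\mu=y_\mu$ and $x_{\mu\mu'}=x_\mu+x_{\mu'}$, so $W$ is the derivative in the direction $(s_jx_{s_j})_j$.
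\end{proof}

\subsection{A system of inequalities in three blocks} \label{sub:system}
We make the following choices. All inequalities between phases are required for every $Z_s$ with $s\in R$, which is possible because $R$ is compact.
\begin{itemize}
\item Take positive $p,q\in L$ such that $p-q$ is positive and $\phi(p)<\phi(q)$. Any positive $p$ will do, with $q$ short and close to the ray through $e_1$.
\item Take a finite set $\cU\ni p,q,p-q$ of positive vectors on which no non-zero real quadratic form vanishes identically. Put $\cV=\{(1,1),(1,2),(2,1)\}\subset\IZ^2$.
\item Take a positive $r\in L$ with $\phi(r)>\phi(u)$ for all $u\in\cU$.
\end{itemize}
For a rational number $0<\eta<1/2$, define $\rho\colon L\otimes\IQ^2\to L$ by
\[ \rho(u\otimes v)=\tfrac12(v_1+v_2)\,u+\eta(v_1-v_2)\,u_1e_1 . \]
The coordinates of $L\otimes\IQ^2$ are indexed by the poset $\{1,\ldots,n\}\times\{1,2\}$. For a subset $J$ of this poset, let $(u\otimes v)_J$ be obtained by setting the coordinates outside $J$ to zero. We fix $\eta$ so small that
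\begin{equation} \label{eq:eta}
\phi\big(\rho((u\otimes v)_J)\big)<\phi\big(\rho(u\otimes v)\big)<\phi(r)
\end{equation}
for all $u\in\cU$, $v\in\cV$ and all non-empty, proper, upward closed subsets $J$. To see that this is possible, note that \eqref{eq:basis} gives \eqref{eq:eta} at $\eta=0$, except for an equality when $J=\{1,\ldots,n\}\times\{2\}$. For this $J$ the inequality holds when $\eta>0$, as $\phi(\frac12u-\eta u_1e_1)<\phi(\frac12u+\eta u_1e_1)$.

Now set
\[ \Gamma=(L\otimes\IQ^2)\oplus L\oplus L, \qquad \Pi=(\rho,\mathrm{id},\mathrm{id})\colon\Gamma\to L . \]
We call the summands \emph{blocks} $0$, $1$ and $2$. For $u\in L$, let $u^{(0)}=u\otimes(1,1)$, and let $u^{(1)},u^{(2)}$ be the copies of $u$ in blocks $1$ and $2$. Then $\Pi(u^{(j)})=u$. Consider the following finite list of pairs $(\gamma,\gamma')$ in $\Gamma$.
\begin{enumerate}[label=(\alph*)]
\item For $u\in\cU$, $v\in\cV$ and $w=\rho(u\otimes v)$, the pairs
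\[ (u\otimes v,\,w^{(1)}), \qquad (w^{(1)},\,w^{(2)}), \qquad (w^{(2)},\,u\otimes v). \]
\item For each parallel pair $(u,u')$, the pairs $(u^{(1)},u'^{(2)})$ and $(u'^{(1)},u^{(2)})$.
\item The four pairs
\begin{align*}
&\text{(c1)}\ \ \big((p+r)^{(1)}-p^{(0)},\ r^{(2)}\big), &&\text{(c2)}\ \ \big((p-q)^{(2)},\ p^{(0)}-q^{(1)}\big),\\
&\text{(c3)}\ \ \big((p-q)^{(0)},\ p^{(1)}-q^{(2)}\big), &&\text{(c4)}\ \ \big((p+q)^{(2)}-p^{(1)},\ q^{(0)}\big).
\end{align*}
\item The pair $\big((h_1+g_f)^{(1)},\,h_1^{(2)}\big)$.
\end{enumerate}
Each pair stands for the inequality $\phi(\gamma)\leq\phi(\gamma')$. For the central charges $Z_s\Pi$, the inequalities (a)--(c) are equalities. Informally, (a) makes the central charges of the three blocks proportional, (c) makes them equal, (b) makes them of the form $Z_s$, and (d) says that $s\in R$. We need this to first order only.

\begin{lemma} \label{lem:rigid}
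Let $s\in R$, and let $W\colon\Gamma\to\IC$ be linear with $W(g_1^{(1)})=W(h_1^{(1)})=0$. Suppose that
\[ \im\frac{W(\gamma)}{Z_s\Pi(\gamma)}\leq\im\frac{W(\gamma')}{Z_s\Pi(\gamma')} \]
for all pairs in \textup{(a)--(c)}. Then $W$ is a directional derivative at $s$ of the map $s\mapsto Z_s\Pi$.
\end{lemma}

\begin{proof}
We begin with an observation. Let $Z,\Delta\colon L\to\IC$ be linear, with $\re Z$ and $\im Z$ linearly independent. If $\omega(Z(u),\Delta(u))=0$ for all $u\in\cU$, then $\re Z\cdot\im\Delta=\im Z\cdot\re\Delta$ as quadratic forms. By unique factorisation, $\Delta$ is a real multiple of $Z$.

Let $W_1\colon L\to\IC$ be the restriction of $W$ to block $1$, and let $\Delta=W-W_1\Pi$. The pairs in (a) and (c) satisfy $\Pi(\gamma)=\Pi(\gamma')$, so their inequalities also hold with $\Delta$ in place of $W$. Those in (a) form cycles and $\Delta$ vanishes on block $1$, so both sides of each of them are zero. By the observation, there are real numbers $\lambda_2$ and $\lambda_v$, for $v\in\cV$, with
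\[ \Delta(u^{(2)})=\lambda_2Z_s(u), \qquad \Delta(u\otimes v)=\lambda_vZ_s\rho(u\otimes v) \qquad\text{for all } u\in L. \]
We have $(1,2)+(2,1)=3\cdot(1,1)$, and the two maps $Z_s\rho(-\otimes(1,2))$ and $Z_s\rho(-\otimes(2,1))$ are linearly independent because $\eta\neq0$. Hence the three $\lambda_v$ have a common value $\lambda_0$.

The inequalities (c1)--(c4) now read
\[ -\lambda_0\im\frac{Z_s(p)}{Z_s(r)}\leq0\leq\lambda_0\im\frac{Z_s(p)}{Z_s(p-q)}, \qquad
\lambda_2\im\frac{Z_s(p+q)}{Z_s(q)}\leq0\leq-\lambda_2\im\frac{Z_s(q)}{Z_s(p-q)} . \]
Since $\phi(p-q)<\phi(p)<\phi(p+q)<\phi(q)<\phi(r)$, they force $\lambda_0=\lambda_2=0$. So $W=W_1\Pi$, and by (b) we can apply Lemma~\ref{lem:tangent} to $W_1$.
\end{proof}

\subsection{Thickening}
We relax the inequalities (a)--(c) so that they have an open set of solutions. In each of these pairs, the component of $\gamma'$ in the lowest block that it involves has the form $u\otimes v$ or $u^{(j)}$, with $u$ positive. For $\epsilon>0$, replace this $u$ by $u+\epsilon e_1$. Leaving (d) unchanged, we call the result the \emph{$\epsilon$-list}. We normalise central charges by passing to the affine space
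\[ \cS=\{Z\in\Hom(\Gamma,\IC)\mid Z(g_1^{(1)})=\zeta,\ Z(h_1^{(1)})=\zeta'\}. \]

\begin{proposition} \label{prop:region}
Let $\Omega\subseteq\cS$ be a neighbourhood of $\{Z_s\Pi\mid s\in R\}$. For all small $\epsilon>0$ there is an open subset $\cC\subset\cS$, with compact closure in $\Omega$, such that:
\begin{enumerate}[label=(\arabic*)]
\item $\cC$ is homotopy equivalent to $K$;
\item for $Z\in\cC$, all pairs in the $\epsilon$-list satisfy $\phi(\gamma)<\phi(\gamma')$;
\item for $Z\in\partial\cC$, some pair in the $\epsilon$-list satisfies $\phi(\gamma)=\phi(\gamma')$.
\end{enumerate}
\end{proposition}

The proof uses a standard perturbation argument; compare \cite{GJR}.

\begin{lemma} \label{lem:perturb}
Let $H_0,\ldots,H_l$ be smooth functions on $\IR^N\times\IR$, and put $\chi_\epsilon=\min_iH_i(-,\epsilon)$. Suppose that $C=\{\chi_0\geq0\}$ lies in an open ball $B$. Suppose also that there is a smooth vector field $\Xi$ on $\IR^N$ such that, for each $i$, we have $\Xi H_i(-,0)>0$ at all points of $C$ where $H_i(-,0)$ vanishes. Then for small $\epsilon$, the set $B\cap\{\chi_\epsilon>0\}$ has closure in $B$ and is homotopy equivalent to $\{\chi_0>0\}$.
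\end{lemma}

\begin{proof}
By compactness there are $\delta,c>0$ such that the following hold for all $\epsilon$ near $0$: first, $\chi_\epsilon<-\delta$ on $\partial B$; second, $|\chi_\epsilon-\chi_0|<\delta/4$ on $B$; third, $\Xi H_i(-,\epsilon)>c$ at all points of $B$ where $H_i(-,\epsilon)=\chi_\epsilon\in[-\delta,\delta]$. So $\chi_\epsilon$ grows at rate at least $c$ along the flow of $\Xi$ while its value lies in $[-\delta,\delta]$. The forward flow therefore preserves the sets $B_\epsilon(t)=B\cap\{\chi_\epsilon>t\}$ with $|t|<\delta$, and at time $2\delta/c$ it maps each of them into all the others. For fixed $\epsilon$, the inclusions among them are thus homotopy equivalences. In the chain
\[ B_0(\delta/2)\subseteq B_\epsilon(\delta/4)\subseteq B_0(0)\subseteq B_\epsilon(-\delta/4) \]
both composites of two consecutive inclusions are homotopy equivalences, hence so are all three inclusions.
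\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:region}]
Each $Z\in\cS$ can be written uniquely as $Z_s\Pi+W$, where $s_j$ is the $\zeta$-coordinate of $Z(g_{s_j}^{(1)})$ in the real basis $\zeta,\zeta'$ of $\IC$. Here $W$ ranges over a real vector space $\mathcal W$ which contains no non-zero directional derivative of $s\mapsto Z_s\Pi$.

Substitute $Z=Z_s\Pi+\epsilon W$. Let $H_0(s,W,\epsilon)=\omega(Z(\gamma),Z(\gamma'))$ for the pair (d), and let $H_i(s,W,\epsilon)=\epsilon^{-1}\omega(Z(\gamma),Z(\gamma'))$, $i\geq1$, for the other pairs of the $\epsilon$-list. These are polynomials, and by \eqref{eq:f}
\[ H_0(s,W,0)=2f(s), \qquad H_i(s,W,0)=l_i(s,W)+c_i(s), \]
with $l_i$ linear in $W$. Let $s\in R$. Then $c_i(s)>0$, since $e_1$ has larger phase than any positive vector. The conditions $l_i(s,W)\geq0$ are the hypotheses of Lemma~\ref{lem:rigid}, so for $W\in\mathcal W$ they imply $W=0$. As $R$ is compact, there is a constant $c>0$ with $\min_il_i(s,W)\leq-c\|W\|$ on $R\times\mathcal W$.

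It follows that $C=\{\chi_0\geq0\}\subset\IR^d\times\mathcal W$ is compact. Scaling $W$ gives a deformation retraction of $\{\chi_0>0\}$ onto $\{f>0\}\times\{0\}$. Consider the vector field $\Xi=(\nabla f,-tW)$ for a constant $t$. Where $H_0=0$, we have $\Xi H_0=2|\nabla f|^2>0$. At points of $C$ with $H_i=0$, $i\geq1$, the derivative $\Xi H_i$ is the sum of $tc_i(s)$ and a bounded term independent of $t$. For large $t$, Lemma~\ref{lem:perturb} applies. Let $\cC$ be the image of $B\cap\{\chi_\epsilon>0\}$ under the diffeomorphism $(s,W)\mapsto Z_s\Pi+\epsilon W$. Its closure lies in any given neighbourhood of $\{Z_s\Pi\mid s\in R\}$ once $\epsilon$ is small, because $B$ is bounded and $H_0\to2f$ uniformly on $B$. In particular all $Z(\gamma)$ and $Z(\gamma')$ lie in $\IH$ there, and (1)--(3) follow.
\end{proof}

\section{Construction of the algebra}
\label{sec:algebra}

\noindent
We now turn the inequalities into an algebra. In this section we use finitely many strict inequalities between phases, all consequences of \eqref{eq:basis}, \eqref{eq:eta} and the choice of $p,q,r$. They hold for $Z_s\Pi$ with $s\in R$ and $\epsilon=0$. We fix a neighbourhood $\Omega$ and a rational $\epsilon>0$ so small that they persist for all $Z\in\Omega$ and for the $\epsilon$-list, and we take $\cC$ from Proposition~\ref{prop:region}.

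By an \emph{entry} we mean an occurrence of a vector as a member of a pair in the $\epsilon$-list. An entry is either a single \emph{term} or a difference of two terms in consecutive blocks, where a term is a vector $u\otimes v$, $u^{(1)}$ or $u^{(2)}$ with $u$ positive. The four entries with two terms are called \emph{mixed}. The \emph{level} $\ell(\gamma)\in\{0,1,2\}$ of an entry is the block of the term which has a plus sign. After multiplying all entries by a positive integer, we may assume that all the vectors $u$ have integer coordinates.

Inspection of the list shows that each pair $(\gamma,\gamma')$ is of one of two kinds.
\begin{itemize}
\item \emph{Forward}: $\ell(\gamma')=\ell(\gamma)+1$, and the blocks involved in $\gamma$ precede those involved in $\gamma'$.
\item \emph{Backward}: $\ell(\gamma)=2$ and $\ell(\gamma')=0$, and $\gamma$ does not involve block $0$. These are the third pairs in (a), together with (c2) and (c4).
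\end{itemize}
In both cases $\gamma$ and $\gamma'$ have no block in common, so they are linearly independent.

\subsection{The initial algebra}
Give each occurrence of a term its own \emph{colour}. Let $Q$ be the quiver with vertices $1,\ldots,n$ which has, for each term $u\otimes v$ or $u^{(j)}$, exactly $u_ku_{k+1}$ arrows $k\to k+1$ of that colour. Let $M(u)$ be the representation of dimension vector $u$ in which these arrows act by a basis of $\Hom(\kk^{u_k},\kk^{u_{k+1}})$, while arrows of other colours act by zero. In the same way we define a quiver $Q'$ with vertices $1,2$ and, for each term $u\otimes v$, a representation $M'(v)$. Set
\[ \Lambda=\Lambda_0\times\Lambda_1\times\Lambda_2, \qquad \Lambda_0=\kk Q\otimes\kk Q', \qquad \Lambda_1=\Lambda_2=\kk Q . \]
This algebra is triangular, with the vertices ordered block by block. The \emph{coloured module} of a term $u\otimes v$ is the $\Lambda_0$-module $M(u)\otimes M'(v)$. That of $u^{(j)}$, for $j=1,2$, is the $\Lambda_j$-module $M(u)$.

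\begin{lemma} \label{lem:colours}
Coloured modules have endomorphism ring $\kk$. If $X,X'$ are coloured $\Lambda_0$-modules of different colours, then $\Ext^k_\Lambda(X,X')=0$ for $k\neq2$. Moreover, $\Sigma^{-2}\nu X$ is a $\Lambda_0$-module.
\end{lemma}

\begin{proof}
An endomorphism of $M(u)$ commutes with all linear maps between consecutive spaces, so it is a scalar. Consider a morphism $M(u)\to M(u')$ between representations of different colours. The arrows of the second colour show that it vanishes at all vertices but the last, and those of the first colour show that it vanishes at all but the first. So only $\Ext^1(M(u),M(u'))$ can be non-zero. Also, $M(u)$ is not projective, as some arrow does not act injectively, and hence $\nu M(u)=\Sigma\tau M(u)$. The same holds for $M'(v)$. Now use the K\"unneth formula.
\end{proof}

Identify $K_0(\Db(\Lambda))\otimes\IQ$ with $\Gamma$ so that, for a $\Lambda_j$-module $X$, the class of $\Sigma^jX$ is the dimension vector of $X$ in block $j$. Each $Z\in\Omega$ maps the coordinate vectors of $\Gamma$ into $\IH$. It therefore defines a stability condition $\sigma_Z$, depending continuously on $Z$, with heart
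\[ \modc{\Lambda_0}\times\Sigma\modc{\Lambda_1}\times\Sigma^2\modc{\Lambda_2}. \]

\begin{lemma} \label{lem:semistable}
The coloured module of a term $x$ in block $j$ is $\sigma_Z$-semistable of phase $\phi(x)-j$.
\end{lemma}

\begin{proof}
Let $N$ be a submodule of $M(u)\otimes M'(v)$, and let $t(k,l)=\dim N_{k,l}/u_kv_l$. Let $V'\subseteq\kk^{v_l}$ be minimal with $N_{k,l}\subseteq\kk^{u_k}\otimes V'$. Then $N_{k+1,l}\supseteq\kk^{u_{k+1}}\otimes V'$, so $t(k,l)\leq t(k+1,l)$. Likewise $t(k,1)\leq t(k,2)$. Hence $t$ is a convex combination of indicator functions of upward closed subsets $J$, and the class of $N$ is a convex combination of the $(u\otimes v)_J$. Semistability follows from \eqref{eq:eta}. For $M(u)$ the same argument applies, using \eqref{eq:basis}.
\end{proof}

\subsection{Three rounds of square-zero extensions}
Choose an integer $m$ such that
\begin{equation} \label{eq:m}
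\frac{|Z(\gamma)|}{|Z(\gamma')|}+\frac{|Z(\gamma')|}{|Z(\gamma)|}<m
\end{equation}
for all pairs in the $\epsilon$-list and all $Z$ in the compact set $\overline{\cC}$.

We extend $\Lambda$ repeatedly, and at each step we select one of the functors $\iota$ and $I$. Along the selected functors we identify Grothendieck groups and, by Proposition~\ref{prop:transfer}, transport the stability conditions $\sigma_Z$ for $Z\in\cC$. We keep the name $\sigma_Z$ for the transported stability conditions, and a module keeps its name after inflation. None of the algebras or modules depends on $Z$.

\medskip\noindent{\it Round 1: mixed entries.}
Let $\gamma=\pm(x-y)$ be a mixed entry, with terms $x$ in block $j$ and $y$ in block $j+1$ and with coloured modules $X$ and $Y$. In each of the four cases $\phi(x)<\phi(y)$. We form the extension $[X,Y;1]$ and select $\iota$. We treat the mixed entry of (c2) first.

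The functor $\iota$ adjoins one morphism from $X$, of phase $\phi(x)-j$, to $\Sigma Y$, of phase $\phi(y)-j$. So $\sigma_Z$ has a gap. Proposition~\ref{prop:kronecker}, for a representation of dimension $(1,1)$, gives a non-split extension $0\to Y\to E_\gamma\to X\to0$ which is semistable for every $\sigma_Z$. It has class $(-1)^j(x-y)$ and phase between $\phi(y)-j-1$ and $\phi(x)-j$. Thus its phase is $\phi(\gamma)-j$ if $\gamma=x-y$, and $\phi(\gamma)-j-1$ if $\gamma=y-x$.

For an entry $\gamma$ which is a single term, let $E_\gamma$ be its coloured module. Then, for all entries,
\begin{equation} \label{eq:E}
E_\gamma \text{ is a $\sigma_Z$-semistable module of class } (-1)^{\ell(\gamma)}\gamma \text{ and phase } \phi(\gamma)-\ell(\gamma).
\end{equation}

\medskip\noindent{\it Round 2: forward pairs.}
For each forward pair $(\gamma,\gamma')$ in turn, we have $E_\gamma\prec E_{\gamma'}$. We form the extension $[E_\gamma,E_{\gamma'};m]$ and select $\iota$. This adjoins $m$ morphisms from $a=E_\gamma$ to $b=\Sigma E_{\gamma'}$. By \eqref{eq:E},
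\begin{equation} \label{eq:ab}
[a_+]=(-1)^{\ell(\gamma)}\gamma, \qquad [b_-]=(-1)^{\ell(\gamma)}\gamma', \qquad \phi^-(b)-\phi^+(a)=\phi(\gamma')-\phi(\gamma)\in(0,1).
\end{equation}
In particular, $\sigma_Z$ has a gap. Let $B$ be the algebra obtained at the end of this round.

For the backward pairs we need to understand the Serre functor of $B$.

\begin{lemma} \label{lem:bottom}
Let $(\gamma,\gamma')$ be a backward pair, and let $X$ be the coloured module of the term of $\gamma'$ in block $0$. Let $T_{\gamma'}$ be the module $\Sigma^{-2}\nu_\Lambda X$, inflated to $B$. For every $Z\in\cC$, the HN factor of smallest phase of $\nu_B^{-1}T_{\gamma'}$ is $\Sigma^{-2}E_{\gamma'}$.
\end{lemma}

\begin{proof}
In each extension $[X',Y';m']$ formed so far, $Y'$ is supported in blocks $1$ and $2$. So Lemma~\ref{lem:extension}(4) gives $\nu_B^{-1}T_{\gamma'}\cong\Sigma^{-2}B\lotimes_\Lambda X$. It suffices to show that
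\begin{equation} \label{eq:bottom}
B\lotimes_\Lambda X\in\cP(>\phi(\gamma'))*\{E_{\gamma'}\} .
\end{equation}
We induce $X$ along the extensions one at a time. By Lemma~\ref{lem:extension}(1) and adjunction, at the step $[X',Y';m']$ the new induced object maps to the inflation of the previous one, and the cocone is a sum of objects $\Sigma^kY'$ with $\Ext^k_\Lambda(X,X'|_\Lambda)\neq0$. The restriction $X'|_\Lambda$ is a direct sum of coloured modules.

Suppose that none of these has the colour of $X$. Then only $k=2$ occurs, by Lemma~\ref{lem:colours}, and only when $X'$ involves block $0$. With one exception, $Y'$ then has phase in $(-1,0)$, so that $\Sigma^2Y'$ has phase greater than $1$. The exception is the forward pair (c1). There the phase of $\Sigma^2Y'$ is close to $\phi(r)$, and so it exceeds $\phi(\gamma')$ by \eqref{eq:eta} and the choice of $r$. In all these steps the cocone lies in $\cP(>\phi(\gamma'))$. Inflation preserves phases, so this proves \eqref{eq:bottom} when $\gamma'$ is a single term, in which case $X=E_{\gamma'}$.

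The colour of $X$ can occur in $X'$ only if $\gamma'$ is the mixed entry of (c2), and only at the very first step $[X,Y;1]$. Here $Y$ is the coloured module of the term $q^{(1)}$. The cohomology of $IX$ in negative degrees consists of copies of $Y$, and $\Sigma Y$ has phase $\phi(q^{(1)})>\phi(\gamma')$. Since $\Hom(X,X)=\kk$, the module $H^0(IX)$ is an extension with submodule $Y$ and quotient $X$. It does not split, because $\Hom(IX,\iota Y)=\Hom_\Lambda(X,Y)=0$. By \eqref{eq:adjoin}, $\Ext^1(\iota X,\iota Y)$ is one-dimensional, so $H^0(IX)\cong E_{\gamma'}$. Thus $IX$ has the form required in \eqref{eq:bottom}, and the previous paragraph deals with all later steps.
\end{proof}

\noindent{\it Round 3: backward pairs.}
For each backward pair $(\gamma,\gamma')$ in turn, we have $T_{\gamma'}\prec E_\gamma$. We form the extension $[T_{\gamma'},E_\gamma;m]$ and select $I$. This adjoins $m$ morphisms from $a=E_\gamma$ to $b=\nu^{-1}T_{\gamma'}$.

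All modules $T_{\gamma'}$ are supported in block $0$, and all modules $E_\gamma$ of this round in blocks $1$ and $2$. By Lemma~\ref{lem:extension}(1) and (4), $a$ and $b$ are therefore the images of the objects $E_\gamma$ and $\nu_B^{-1}T_{\gamma'}$ of $\Db(B)$ under the preceding induction functors. These functors preserve HN filtrations. So \eqref{eq:E} and Lemma~\ref{lem:bottom} show that \eqref{eq:ab} holds again, and $\sigma_Z$ has a gap.

\medskip
Let $A$ be the algebra obtained at the end of Round 3.

\begin{proposition} \label{prop:algebra}
The algebra $A$ is triangular, of global dimension at most six. There is a continuous map $\cC\to\stab{\Db(A)}$, $Z\mapsto\sigma_Z$, such that $\sigma_Z$ has central charge $Z$. For each pair $(\gamma,\gamma')$ in the $\epsilon$-list and all integers $x,y>0$ with $x^2+y^2\leq mxy$, there is a $\sigma_Z$-semistable object of class $x\gamma-y\gamma'$.
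\end{proposition}

\begin{proof}
Each added bimodule leads from earlier blocks to strictly later ones. So $A$ is a triangular matrix algebra with diagonal entries $\Lambda_0,\Lambda_1,\Lambda_2$, which have global dimensions $2,1,1$. The global dimension of a $2\times2$ triangular matrix algebra is at most one more than the sum of those of its diagonal entries. Using this twice gives the bound six.

Continuity follows from Proposition~\ref{prop:transfer}. By \eqref{eq:ab}, Lemma~\ref{lem:generic} and Proposition~\ref{prop:kronecker}, a semistable object of class $\pm(x\gamma-y\gamma')$ appears at the step belonging to $(\gamma,\gamma')$. It stays semistable at all later steps, and a suspension corrects the sign.
\end{proof}

\section{The stability manifold of $\Db(A)$}

\noindent
We can now prove the main theorem.

\begin{theorem} \label{thm:main}
Let $K$ be a connected finite CW complex. There is a triangular $\kk$-algebra $A$, of global dimension at most six, such that $\stab{\Db(A)}$ has a connected component which is homotopy equivalent to $K$.
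\end{theorem}

\subsection{The component}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $A$ from Proposition~\ref{prop:algebra}, and consider the map
\[ \cC\times\GLt\to\stab{\Db(A)}, \qquad (Z,g)\mapsto\sigma_Z\cdot g . \]
Composition gives an open embedding $\cS\times\mathrm{GL}_2^+(\IR)\to\Hom(\Gamma,\IC)$. The kernel of $\GLt\to\mathrm{GL}_2^+(\IR)$ acts freely on stability conditions, by even suspensions. Together with \ref{S1}, this shows that our map is an open embedding. Since $\GLt$ is contractible, its image $U$ is homotopy equivalent to $K$, and in particular connected. It remains to prove that $U$ is closed.

Let $\sigma_{Z_j}\cdot g_j$ converge to a stability condition $\sigma'$ with central charge $Z'$. The central charges of the sequence are $G_jZ_j$ with $G_j\in\mathrm{GL}_2^+(\IR)$. Evaluating on $g_1^{(1)}$ and $h_1^{(1)}$ shows that $G_j$ converges to a real linear map $G$. Passing to a subsequence, we may assume that $Z_j\to Z\in\overline{\cC}$. Then $Z'=GZ$.

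\emph{Case 1: the image of $Z'$ is not contained in a real line.} Then $G$ is invertible. By \ref{S1}, the $\sigma_{Z_j}\cdot g_j$ satisfy the support property with a common constant. The $\sigma_{Z_j}$ have the same semistable objects and the $G_j$ are bounded, so the $\sigma_{Z_j}$ also have a common constant $C$. We apply this to the objects from Proposition~\ref{prop:algebra} and let $j\to\infty$. For each pair in the $\epsilon$-list, we obtain
\[ \|x\gamma-y\gamma'\|\leq C\,|xZ(\gamma)-yZ(\gamma')| \]
for all positive integers with $x^2+y^2<mxy$. By homogeneity and continuity, the same holds for all positive real numbers with this property. By \eqref{eq:m} we may take $x=|Z(\gamma')|$ and $y=|Z(\gamma)|$. The left-hand side is non-zero, as $\gamma$ and $\gamma'$ are linearly independent. Hence $\phi(\gamma)\neq\phi(\gamma')$ for every pair, and Proposition~\ref{prop:region}(3) shows that $Z\in\cC$.

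Now both $\sigma_{Z_j}$ and $\sigma_{Z_j}\cdot g_j$ converge, so the $g_j$ change phases by bounded amounts. As $G_j\to G$, a subsequence of the $g_j$ converges to some $g$. Therefore $\sigma'=\sigma_Z\cdot g\in U$.

\emph{Case 2: the image of $Z'$ is contained in a real line.} After a rotation we may assume that $Z'$ is real. By \ref{S1}, identify a neighbourhood of $\sigma'$ with a Euclidean ball centred at $Z'$. Central charges with image in a real line form a closed real algebraic subset of codimension $\dim\Gamma-1\geq2$, so its complement $N$ in the ball is connected. The set $U\cap N$ is non-empty and open, and by Case 1 it is closed in $N$. Thus $N\subseteq U$. However, $N$ is preserved by complex conjugation, which changes the sign of the function $Z''\mapsto\omega(Z''(g_1^{(1)}),Z''(h_1^{(1)}))$, and this function is positive on $U$. So this case cannot occur.
\end{proof}

\subsection{Consequences}

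\begin{corollary} \label{cor:groups}
Every finitely presented group is the fundamental group of a connected component of $\stab{\Db(A)}$, for some triangular algebra $A$ of global dimension at most six. Likewise, any finite sequence of finitely generated abelian groups occurs as the homology of such a component in degrees $1,2,\ldots$
\end{corollary}

\begin{proof}
Take $K$ to be a presentation complex, or a wedge of Moore spaces.
\end{proof}

Following \cite{BPP}, a heart is \emph{algebraic} if it has finite length and finitely many simple objects. In $\Db(A)$ these are the hearts which correspond to silting objects \cite{KY}.

\begin{corollary}
No stability condition in the component $U$ has an algebraic heart.
\end{corollary}

\begin{proof}
The stability conditions with a given algebraic heart form a connected set. This set contains a point at which all simple objects have central charge $i$. But no central charge in $U$ has its image in a real line.
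\end{proof}

Finally, we pass to Calabi--Yau categories. For $N>0$, let $A_N=A\ltimes\Sigma^{-N}A^*$ be the graded trivial extension, regarded as a dg algebra with zero differential. Let $\sD_N$ be the triangulated subcategory of its derived category generated by the image of $F=A_N\lotimes_A-$ on $\Db(A)$. It is Hom-finite, and it is $N$-Calabi--Yau because $A_N^*\cong\Sigma^NA_N$ as bimodules.

\begin{corollary} \label{cor:CY}
For all large $N$, the manifold $\stab{\sD_N}$ has a connected component which is homotopy equivalent to $K$.
\end{corollary}

\begin{proof}
The functor $F$ has the left inverse $A\lotimes_{A_N}-$ and its image generates, so it is an enlargement. Adjunction and Serre duality give
\[ \Hom(FE,FE')=\Hom(E,E')\oplus\Hom(E',\Sigma^NE)^* . \]
The objects $A$ and $A^*$ are fixed iterated extensions of suspensions of the images of the simple $\Lambda$-modules under the selected functors. So there is a constant $c$ such that their phases lie in $[-c,c]$ for every $\sigma_Z$. If $E$ is semistable of phase $\phi$ and $H^k(E)\neq0$, then $\Hom(A,\Sigma^kE)$ and $\Hom(\Sigma^kE,A^*)$ are non-zero, whence $|\phi+k|\leq c$. As $A$ has global dimension at most six, a non-zero morphism between semistable objects raises the phase by at most $2c+6$.

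Let $N\geq2c+8$. Then $\Hom(E',\Sigma^NE)\neq0$ implies $\phi^+(E')\geq\phi^-(E)+2$. Thus $(0,1)$ is a gap for $F$ and every $\sigma_Z$. By Proposition~\ref{prop:transfer}, the family $F_*\sigma_Z$ is continuous, has central charges $Z$, and has semistable objects of the classes listed in Proposition~\ref{prop:algebra}. These are the only properties of the family used in the proof of Theorem~\ref{thm:main}, so that proof applies to $\sD_N$.
\end{proof}

\end{document}
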